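# Limit laws for continued fractions and modular symbols with a fixed denominator

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $a$ be a random reduced residue modulo $q$, and let $q\to\infty$ through all integers. We prove that the number of steps of the Euclidean algorithm on $a/q$ is asymptotically Gaussian, with error $O(\log\log q/\sqrt{\log q})$. We obtain the limit laws of the Dedekind sum and of the sum and maximum of the partial quotients. We also prove the Mazur–Rubin conjecture on the normal distribution of modular symbols for individual denominators, and its analogue in every even weight. These laws were previously known after averaging over the denominator.

## 1. Introduction

Let $\mathbb P_q$ be the uniform probability on the reduced fractions $a/q\in(0,1)$, with expectation $\mathbb E_q$. Let $\mathbb P_{\le Q}$ be the uniform probability on the reduced fractions in $(0,1)$ with denominator at most $Q$. Write $a/q=[0;a_1,\dots,a_r]$ with $a_r\ge2$, and let $\bar a\in(0,q)$ be the inverse of $a$ modulo $q$.

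### 1.1. Known results

The following laws hold on average over the denominator. We use them to identify our limits.

**(K1)** (Hensley [H2] for $c=1$, with a weaker rate; Baladi–Vallée [BV, Theorem 3].) Let $c:\mathbb N\to[0,\infty)$ be not identically zero, with $c(n)=O(\log 2n)$, and put $S_c=\sum_jc(a_j)$. There are $\mu_c,\sigma_c>0$ such that, under $\mathbb P_{\le Q}$, the variable $S_c$ has mean $\mu_c\log Q+O(1)$ and variance $\sigma_c^2\log Q+O(1)$. The distribution function of $(S_c-\mu_c\log Q)/(\sigma_c\sqrt{\log Q})$ is uniformly within $O(1/\sqrt{\log Q})$ of the standard normal distribution function $\Phi$.

**(K2)** Under $\mathbb P_{\le Q}$, as $Q\to\infty$:

- $2\pi s/\log Q$ tends to the standard Cauchy law, where $s$ is the Dedekind sum (Vardi [V]);
- $(\sum_ja_j)/\log Q-\frac{12}{\pi^2}\log\log Q$ tends to a $1$-stable law $\mathcal S$ (Bettin–Drappeau [BD]);
- the probability that $\max_ja_j\le t\log Q$ tends to $e^{-12/(\pi^2t)}$ for each $t>0$ (Hensley [H1]).

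**(K3)** (Petridis–Risager [PR] for $k=2$; Nordentoft [N].) Let $f\ne0$ be a holomorphic cusp form of even weight $k$ for $\Gamma_0(m)$. Put
$$\mathcal L(x)=\frac{(2\pi)^{k/2}}{\Gamma(k/2)}\int_0^\infty f(x+iy)\,y^{k/2}\frac{dy}{y}\quad(x\in\mathbb Q),\qquad C_f=\frac{(4\pi)^k\|f\|^2}{(k-1)!\,\operatorname{vol}(\Gamma_0(m)\backslash\mathbb H)},$$
where $\|f\|$ is the Petersson norm. Thus $\mathcal L(x)$ is the central value of the additively twisted $L$-function. For $k=2$ it is the modular symbol $2\pi i\int_{i\infty}^xf(z)\,dz$.

Over the fractions with denominator at most $Q$ and divisible by $m$, the variable $\mathcal L/\sqrt{C_f\log Q}$ tends in law to $X+iY$, with $X,Y$ independent standard normal. Over those with denominator at most $Q$ and coprime to $m$, the mean of $|\mathcal L|^{2n}$ is $O_{f,n}((\log Q)^n)$.

The normal law in (K3) is the averaged form of a conjecture of Mazur and Rubin [MR]. A recent preprint [Sq] restricts the average to squarefree denominators.

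For an individual $q$, the best results known to me are the following.

- The mean of the length $r$ is known (Heilbronn [Hei], Porter [P]). Its variance is $O(\log q)$ (Bykovskii [By]).
- The digit frequencies obey a law of large numbers (David–Shapira [DS]).
- The three statistics in (K2) satisfy sharp tail bounds (Aistleitner–Borda–Hauke [ABH]).
- The variance of modular symbols is known asymptotically; see [B+] for prime $q$.

Shkredov [S2] and Zhang [Z] have recently announced a proof of Zaremba's conjecture. That is an existence statement rather than a limit law, and we do not use it.

### 1.2. New results

In the following theorems $q$ is an arbitrary large integer.

**Theorem 1.** For $c$ as in (K1),
$$\sup_x\left|\mathbb P_q\left(\frac{S_c-\mu_c\log q}{\sigma_c\sqrt{\log q}}\le x\right)-\Phi(x)\right|\ll_c\frac{\log\log q}{\sqrt{\log q}},$$
and
$$\mathbb E_q(S_c-\mu_c\log q)^2=\sigma_c^2\log q+O_c\big(\sqrt{\log q}\,\log\log q\big).$$

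The case $c=1$ is the number of steps of the Euclidean algorithm, with $\mu_1=12\log 2/\pi^2$.

**Theorem 2.** Under $\mathbb P_q$, as $q\to\infty$:

1. $2\pi s(a,q)/\log q$ tends to the standard Cauchy law;
2. $(\sum_ja_j)/\log q-\frac{12}{\pi^2}\log\log q$ tends to the stable law $\mathcal S$;
3. $\mathbb P_q(\max_ja_j\le t\log q)\to e^{-12/(\pi^2t)}$ for every $t>0$.

Moreover, Theorems 1 and 2 remain true when $a$ is uniform in any coset of a subgroup of $(\mathbb Z/q)^\times$ of index at most $(\log q)^{c_0}$, where $c_0>0$ is absolute.

**Theorem 3.** For $f$ as in (K3), under $\mathbb P_q$ and as $q\to\infty$,
$$\frac{\mathcal L(a/q)}{\sqrt{C_f\log q}}\ \longrightarrow\ X+iY\quad\text{in law}.$$
If $q$ is restricted to integers coprime to $m$, then also $\mathbb E_q|\mathcal L|^{2n}\sim n!\,(2C_f\log q)^n$ for every fixed $n\ge1$.

### 1.3. Method

The first half of the continued fraction of $a/q$ is a slowly varying function of $a$, and the second half is a slowly varying function of $\bar a$. We show that the two halves are asymptotically independent once a short middle segment is removed. Their joint law is then essentially unchanged when $q$ is replaced by a nearby denominator. So the law for each $q$ must agree with the averaged law.

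The independence comes from the next estimate. Here $\langle F\rangle$ is the mean of $F$ on $\mathbb Z/q$.

**Theorem 4.** For each $m\ge1$ there is $\kappa\in(0,1)$ with the following property. Let $q\ge2$, $L\ge1$, and let $\chi$ be a Dirichlet character modulo $q$. Suppose $F,G:\mathbb Z/q\to\mathbb C$ are bounded by $1$ and
$$\sum_a|F(a+1)-F(a)|\le q/L,\qquad \sum_a|G(a+m)-G(a)|\le q/L.$$
Then
$$\sum_{(a,q)=1}\chi(a)\big(F(a)-\langle F\rangle\big)G(\bar a)\ll_m qL^{-\kappa}.$$

Estimates of this type are due to Moshchevitin, Murphy and Shkredov [MMS] for several classes of moduli. Shkredov [S1], our starting point, obtained them with characters for prime $q$. Zhang [Z] treats all $q$ with an additional factor $q^\varepsilon$. We cannot afford that factor, because our $L$ can be as small as a power of $\log q$.

We prove Theorem 4 in §§2–3 by the Bourgain–Gamburd method [BG], using only published results. Theorems 1–3 are deduced in §§4–5. The middle segment is not controlled exactly, so we obtain neither local limit theorems nor an asymptotic count of fractions with bounded partial quotients.

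## 2. Flattening in $SL_2(\mathbb Z/q)$

Put $G_q=SL_2(\mathbb Z/q)$. For a matrix $\xi$, let $(\xi,q)$ be the gcd of $q$ and the entries of $\xi$. Call a probability measure $\nu$ on $G_q$ *$(C,\beta)$-spread* if
$$\nu\{g:\operatorname{tr}(\xi g)\equiv b \pmod d\}\le Cd^{-\beta}$$
for all $d\mid q$, all $b$, and all $\xi$ with $(\xi,d)=1$. This property is preserved by translation and by convolution with any probability measure.

**Proposition 5.** Given $C,\beta>0$, there is $\eta>0$ such that the following holds for large $q$. If $\nu$ is symmetric and $(C,\beta)$-spread, and $\|\nu\|_2^2\ge q^{-11/4}$, then $\|\nu*\nu\|_2\le q^{-\eta}\|\nu\|_2$.

This is due to Bourgain–Gamburd–Sarnak [BGS] for squarefree $q$, and appears in the preprint [Z] for all $q$. We give a short proof that treats all moduli at once. The use of traces and large commuting sets goes back to Helfgott [Hel]. We need three standard results.

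**(A) Sum–product** [Bo, Theorem 1]. Given $\delta_1,\delta_2>0$, there are $\varepsilon,\delta>0$ such that the following holds for large $q$. Suppose $A\subset\mathbb Z/q$ has $|A|<q^{1-\delta_1}$ and meets more than $d^{\delta_2}$ classes modulo $d$ for each $d\mid q$ with $d>q^\varepsilon$. Then $|A+A|+|A\cdot A|>q^\delta|A|$.

**(B) Weighted Balog–Szemerédi–Gowers** [T]. Let $\nu$ be a symmetric probability measure on a finite group, with $\|\nu*\nu\|_2\ge M^{-1}\|\nu\|_2$ and $M\ge2$. Then there is a symmetric set $H\ni1$ with $|H^j|\le M^{O(j)}|H|$ for all $j$ and $|H|\le M^{O(1)}\|\nu\|_2^{-2}$. Some translate of $H$ has $\nu$-measure at least $M^{-O(1)}$.

**(C) Balog–Szemerédi–Gowers** [TV, §2.5]. Let $A,B$ be subsets of an abelian group, of size at most $T$, and let $M\ge2$. Suppose the sums of some $T^2/M$ pairs in $A\times B$ take at most $MT$ values. Then some $A'\subset A$ has $|A'|\ge M^{-O(1)}T$ and $|A'+A'|\le M^{O(1)}T$.

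**Lemma 6.** Let $P_1,P_2\in\mathbb Z[x,y]$ have degree at most $2$, and let $J$ be their Jacobian determinant. The system $P_1\equiv P_2\equiv0\pmod q$ has at most $\tau(q)4^{\omega(q)}M^4$ solutions with $(J,q)\le M$.

*Proof.* Fix $e=(J,q)$, and let $p^n\|q$ and $p^j\|e$. If $n\le2j$, there are at most $p^{4j}$ solutions modulo $p^n$. Otherwise Hensel's lemma shows that each solution is congruent modulo $p^{n-j}$ to a nonsingular solution in $\mathbb Z_p^2$. By Bézout's theorem there are at most four of these, so there are at most $4p^{2j}$ solutions modulo $p^n$. Multiply over $p$ and sum over $e$. ∎

*Proof of Proposition 5.* Suppose it fails. Then $\|\nu*\nu\|_2\ge q^{-o(1)}\|\nu\|_2$ along a sequence of examples with $q\to\infty$. Write $U\lessapprox V$ for $U\le q^{o(1)}V$.

By (B) there is a symmetric set $H\ni1$ with
$$|H^j|\lessapprox|H|\lessapprox q^{11/4}$$
for every fixed $j$. Restricting $\nu$ to the translate in (B), normalising and translating, we get a probability measure $\sigma$ on $H$ that is $(K_0,\beta)$-spread, with $1\le K_0\lessapprox1$.

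Put $K=(\tau(q)K_0\log q)^{1/\beta}\lessapprox1$. For any $\xi,b$ and $d\mid q$, dividing by $(\xi,d)$ shows that $\operatorname{tr}(\xi g)\equiv b\pmod d$ has $\sigma$-probability at most $K_0(d/(\xi,q))^{-\beta}$. Summing over $d$ gives
$$\sigma\{g:(\operatorname{tr}(\xi g)-b,\,q)>K(\xi,q)\}\le1/\log q.\tag{1}$$
Call a residue or matrix $\xi$ *nondegenerate* if $(\xi,q)\le K^{O(1)}$.

Let $\mathcal T$ be the set of traces $t$ of elements of $H^{10}$ such that $(t-b,q)\le K$ for $b=0,\pm2$. Put $T=|\mathcal T|$, which is positive by (1).

For $y\in G_q$ put $w_y=2y-\operatorname{tr}y$. Then $w_y$ has trace zero and $w_y^2=\Delta_y:=(\operatorname{tr}y)^2-4$. Every $2\times2$ matrix $z$ satisfies $w_yz+zw_y=(\operatorname{tr}z)w_y+\operatorname{tr}(w_yz)$. Hence, if $z$ commutes with $y$,
$$2\Delta_yz=\Delta_y\operatorname{tr}z+\operatorname{tr}(w_yz)\,w_y.\tag{2}$$

**Step 1: a large subset of a torus.** For each $t\in\mathcal T$ choose an element of $H^{10}$ with trace $t$. Their sets of $H$-conjugates are disjoint subsets of $H^{12}$. So one of these elements, $g_0$, has $\lessapprox|H|/T$ conjugates under $H$. It follows that $hg_0h^{-1}$ is constant on some $H'\subset H$ with $|H'|\gtrapprox T$.

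Write $w=w_{g_0}$ and $\Delta=\Delta_{g_0}$; both are nondegenerate. Let $\mathcal Z$ be the ring of matrices modulo $q$ that commute with $g_0$. For $h_0\in H'$ we have $h_0^{-1}H'\subset\mathcal Z$. The ideal $2\Delta\mathcal Z$ has index at most $(2\Delta,q)^4\lessapprox1$. Taking quotients within a most popular coset of this ideal gives
$$D\subset H^2\cap(1+2\Delta\mathcal Z),\qquad |D|\gtrapprox T.$$

By (2), each $z\in D$ has the form $z=\alpha_1+\alpha_2g_0$, where
$$P_1:=\alpha_1^2+(\operatorname{tr}g_0)\alpha_1\alpha_2+\alpha_2^2-1\equiv0\pmod q.$$
The Jacobian of $P_1$ and a polynomial $P_2$ is $\partial P_2$, where $\partial=(\partial_1P_1)\partial_2-(\partial_2P_1)\partial_1$. Direct calculation gives $\partial z=wz$. For the adjugate $z^*$, which is linear in $\alpha_1,\alpha_2$ and equals $z^{-1}$ on $D$, it gives $\partial z^*=-wz^*$. Lemma 6 therefore yields the following, for fixed $g,x$.

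- The map $z\mapsto\operatorname{tr}(gz)$ is $\lessapprox1$-to-one on those $z\in D$ for which $\operatorname{tr}(gwz)$ is nondegenerate.
- The map $z\mapsto\operatorname{tr}(gzxz^{-1})$ is $\lessapprox1$-to-one on those $z\in D$ for which $\operatorname{tr}(g[w,zxz^{-1}])$ is nondegenerate.

Here $[A,B]=AB-BA$.

**Step 2: many trace identities.** Choose $g_1,g_2$ with law $\sigma$ and $z_1,z_2,z_3$ uniformly in $D$, all independently. Put
$$g=g_1z_1,\qquad x=z_3g_2z_2z_3^{-1},$$
$$t_1=\operatorname{tr}g,\quad t_2=\operatorname{tr}x,\quad t_3=\operatorname{tr}(gx),\quad t_4=\operatorname{tr}(gx^{-1}).$$
Since $x+x^{-1}=\operatorname{tr}x$,
$$t_1t_2=t_3+t_4.\tag{3}$$

Let $\Omega$ be the event that all $t_i$ lie in $\mathcal T$ and that
$$\operatorname{tr}(g_1wz_1),\quad\operatorname{tr}(g_2wz_2),\quad[w,x],\quad[w_g,x],\quad\operatorname{tr}(g[w,x])$$
are nondegenerate. We claim that $\Omega$ has probability $1-o(1)$.

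For the $t_i$ and the first two quantities this follows from (1). For the commutators, let $y$ be $g_0$ or $g$, with $\operatorname{tr}y\in\mathcal T$, and let $E=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. Then
$$\operatorname{tr}(E[w_y,x])=\operatorname{tr}([E,w_y]x).$$
The entries of $[E,w_y]$ include $(w_y)_{21}$ and $-2(w_y)_{11}$, so $([E,w_y],q)$ divides $2\Delta_y$. Thus (1), applied to $g_2$, handles both commutators. Finally (1), applied to $g_1$, handles the last quantity.

Given $g_1,g_2$, on $\Omega$ the values $t_1,t_2,t_3$ successively determine $z_1,z_2,z_3$ up to $\lessapprox1$ choices, by Step 1. Therefore
$$\Pr\big(\Omega\text{ and }(t_1,t_2,t_3)=\mathbf t\big)\lessapprox T^{-3}\quad\text{for every }\mathbf t.\tag{4}$$

On $\Omega$, the joint centraliser of $g$ and $x$ in $G_q$ has size $\lessapprox1$. Indeed, if $z$ commutes with both, then (2) gives $\operatorname{tr}(w_gz)[w_g,x]=0$. By (2) again, $z$ is scalar modulo a fixed divisor of $q$ of size $\gtrapprox q$, and this scalar has square $1$.

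By (4), $\gtrapprox T^3$ triples of traces occur on $\Omega$. Conjugating by $H$, we see that each comes from $\gtrapprox|H|$ pairs in $H^5\times H^9$. Hence $T^3|H|\lessapprox|H|^2$, and
$$T\lessapprox q^{11/12}.\tag{5}$$

Let $\mathcal T_1$ be the set of $t\in\mathcal T$ with $\Pr(t_1=t)\ge1/(10T)$. Since $\sigma$ is spread,
$$\text{each class modulo }d\mid q\text{ contains }\lessapprox Td^{-\beta}\text{ elements of }\mathcal T_1.\tag{6}$$
With probability at least $1/2$, both $\Omega$ and $t_1\in\mathcal T_1$ hold. By (4), equation (3) has $\gtrapprox T^3$ solutions in $\mathcal T_1\times\mathcal T^3$.

**Step 3: sum–product.** By pigeonholing we may fix $e_i=(t_i,q)\le K$ for $i=1,2$. For each such $t_i$ choose one unit $y_i$ with $t_i=e_iy_i$. This defines sets of units $Y_1,Y_2$, of size at most $T$.

Each pair $(y_1,y_2)$ accounts for at most $T$ solutions of (3). So there is a set $\mathcal G$ of $\gtrapprox T^2$ pairs for which $e_1e_2y_1y_2$ has $\gtrapprox T$ representations as $t_3+t_4$. Only $\lessapprox T$ residues have so many representations. Thus $y_1y_2$ takes $\lessapprox T$ values on $\mathcal G$. After discarding elements of small degree, we may assume that each $y_1\in Y_1$ lies in $\gtrapprox T$ pairs of $\mathcal G$.

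Apply (C) in $(\mathbb Z/q)^\times$. We get $A_0\subset Y_1$ with $|A_0|\gtrapprox T$ and $|A_0\cdot A_0|\lessapprox T$. Some $y_2$ is paired in $\mathcal G$ with $\gtrapprox T$ elements of $A_0$. Put $\lambda=e_1e_2y_2$. Multiplication by $\lambda$ is $\lessapprox1$-to-one, so $\gtrapprox T^2$ pairs in $\lambda A_0\times(-\mathcal T)$ have their sum in $\mathcal T$.

Now apply (C) additively and take the preimage in $A_0$. We get $A\subset A_0$ with
$$|A|\gtrapprox T,\qquad|A+A|+|A\cdot A|\lessapprox T.$$
By (6), $A$ meets $\gtrapprox d^\beta$ classes modulo each $d\mid q$. By (5), $|A|\lessapprox q^{11/12}$. This contradicts (A) with $\delta_1=1/20$ and $\delta_2=\beta/2$. ∎

## 3. Proof of Theorem 4

Constants in this section may depend on $m$. Put
$$u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad v(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix}.$$
Let $N$ be a large integer. Let $\mu_+$ and $\mu_-$ be the uniform measures on the matrices $u(c)$ and $v(mc)$, respectively, with $c\in\mathbb Z$ and $|c|\le N$. Set
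$$\mu=\mu_+*\mu_-*\mu_-*\mu_+.$$
This is a symmetric measure on $\Gamma=SL_2(\mathbb Z)$, supported on matrices of operator norm at most $N^4$. Write $\mu^{(k)}$ for its $k$-th convolution power.

**Lemma 7.** Every proper affine subspace $Z\subset M_2(\mathbb Q)$ satisfies $\mu^{(4k)}(Z)\le2N^{-k/24}$ for all $k\ge1$.

*Proof.* Let $B\subset\Gamma$ consist of the matrices whose first column $(x,y)$ has $|x|\le|y|$. Each element of $\Gamma$ lies in at most three translates $u(c)B$, and in at most three translates $v(c)B^c$. So the operators $\mu_+1_B$ and $\mu_-1_{B^c}$ on $\ell^2(\Gamma)$ have norm $O(N^{-1/2})$. Inserting $1=1_B+1_{B^c}$ between $\mu_+$ and $\mu_-$, and taking the adjoint of the second bound, shows that $\mu$ has norm at most $N^{-1/3}$ on $\ell^2(\Gamma)$.

A subgroup $\Lambda\le\Gamma$ that is not Zariski dense is virtually solvable, hence amenable. So $\ell^2(\Gamma/\Lambda)$ is weakly contained in $\ell^2(\Gamma)$. This gives Kesten's bound: every coset of $\Lambda$ has $\mu^{(k)}$-measure at most $N^{-k/3}$.

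Let $p_j$ be the supremum of $\mu^{((j+1)k)}(Z)$ over affine subspaces of dimension at most $j$. Then $p_0\le N^{-k/3}$.

Suppose $1\le j\le3$, $\dim Z\le j$, and $z\in Z\cap\Gamma$. The stabiliser $\{\gamma:\gamma Z=Z\}$ lies in $Zz^{-1}$. It is not Zariski dense, because $SL_2$ affinely spans $M_2$. For independent $g,g'$ with law $\mu^{(k)}$, Cauchy–Schwarz gives
$$\mu^{((j+1)k)}(Z)^2\le\mathbb E\,\mu^{(jk)}\big(g^{-1}Z\cap g'^{-1}Z\big)\le p_{j-1}+N^{-k/3}.$$
The last step holds because the intersection has smaller dimension unless $g'g^{-1}$ stabilises $Z$. Induction gives $p_j\le2N^{-k/(3\cdot2^j)}$. ∎

**Lemma 8.** There are $C,\beta>0$, independent of $N$ and $q$, such that $\mu^{(l)}$ modulo $q$ is $(C,\beta)$-spread for $l=\lceil\log q/\log N\rceil$.

*Proof.* Consider a congruence $\operatorname{tr}(\xi g)\equiv b\pmod d$, with $d\mid q$ and $(\xi,d)=1$. It suffices to bound its probability, uniformly in $\xi$ and $b$, under some $\mu^{(l')}$ with $l'\le l$.

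Suppose first that $d\ge N^{65}$. Take the largest $k$ with $N^{65k}\le d$; then $4k\le l$. Consider the vectors $(g,1)\in\mathbb Z^5$, where $g$ runs over the solutions in the support of $\mu^{(4k)}$. The determinant of any five of them is divisible by $d$ and has size at most $120N^{64k}<d$. So it vanishes, and the solutions lie in a proper affine subspace. By Lemma 7 their measure is at most $2N^{-k/24}\le2d^{-1/3120}$.

Now suppose $d<N^{65}$. We may assume $d\ge8m$. After conditioning on one of the two factors $\mu_-$ in $\mu$, we must count zeros modulo $d$ of
$$P(c_1,c_2,c_3)=\operatorname{tr}\big(\xi\,u(c_1)v(mc_2)u(c_3)\big)-b,$$
where each $c_i$ ranges over $2N+1$ consecutive integers. This polynomial has degree at most one in each variable. Its coefficients include $m\xi_{11}$, $m\xi_{12}$, $\xi_{21}$ and $m\xi_{22}$. If it vanishes modulo $d$ on $\prod_i\{c_i,c_i'\}$, then interpolation gives
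$$d\mid m\prod_i(c_i-c_i').$$

Put $M=\lfloor\min(N,\tfrac12(d/m)^{1/3})\rfloor$, and split each range into blocks of between $M$ and $2M$ consecutive integers. Within a product of blocks, the divisibility forces $c_i=c_i'$ for some $i$. If $p$ is the density of zeros in that product, three applications of Cauchy–Schwarz give $p^8\le3/M$. Since $M\gg d^{1/65}$, we get $p\ll d^{-1/520}$. ∎

The *level* of an irreducible representation of $G_q$ is the least $d\mid q$ such that it factors through $G_d$.

**Lemma 9.** There is $\kappa_0>0$ such that, for large $N$, every irreducible unitary representation $\pi$ of level $d>N$ satisfies $\|\pi(\mu_-*\mu_+)\|\le N^{-\kappa_0}$.

*Proof.* Write $\pi$ as a tensor product over the prime powers $p^n\|d$. The kernel of $G_{p^n}\to G_{p^{n-1}}$ is generated by the conjugates of $u(p^{n-1})$. Hence $\pi(u(1))$ has an eigenvalue $\zeta$ of exact order $d$. Conjugation by diagonal matrices shows that $\zeta^{r^2}$ is also an eigenvalue for every unit $r$. Thus
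$$\dim\pi\ge\varphi(d)2^{-\omega(d)-1}\ge d^{1/2}.$$

By Lemma 8 and a bounded number of applications of Proposition 5, there is $l\ll\log d/\log N$ with $\|\mu^{(l)}\|^2_{\ell^2(G_d)}\le d^{-11/4}$. Plancherel's formula gives
$$\dim\pi\cdot\|\pi(\mu)\|^{2l}\le|G_d|\,d^{-11/4}\le d^{1/4}.$$
Therefore $\|\pi(\mu_-*\mu_+)\|^2=\|\pi(\mu)\|\le d^{-1/(8l)}$. ∎

*Proof of Theorem 4.* We may assume that $L$ is large and, after rescaling, that $\langle F\rangle=0$. Put $N=\lfloor\sqrt L\rfloor$.

As in [S1], let $G_q$ act on the functions $\phi$ on primitive vectors of $(\mathbb Z/q)^2$ that satisfy $\phi(\lambda\mathbf x)=\overline{\chi(\lambda)}\phi(\mathbf x)$ for all units $\lambda$. The inner product is the sum over $\mathbb P^1(\mathbb Z/q)$.

Define $\tilde F(a,1)=F(a)$ and $\tilde G(1,b)=\overline{G(b)}$. Extend both by homogeneity, and by zero elsewhere. The sum to be estimated is $\langle\tilde F,\tilde G\rangle$.

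The matrices $u(c)$ translate $F$, and the matrices $v(c)$ translate $G$. So the hypotheses give
$$\|\tilde F-\mu_+\tilde F\|^2+\|\tilde G-\mu_-\tilde G\|^2\ll qN/L.$$
Consequently
$$\langle\tilde F,\tilde G\rangle=\langle\mu_-\mu_+\tilde F,\tilde G\rangle+O(qL^{-1/4}).$$

By Lemma 9, the part of $\tilde F$ of level greater than $N$ contributes $O(qN^{-\kappa_0})$.

Every vector of level $d$ is fixed by $u(d)$. So the part of $\tilde F$ of level $d$ has norm at most that of the average of $\tilde F$ over the group generated by $u(d)$. This averaging replaces $F$ by its means over the classes modulo $d$. These means sum to zero and differ from one another by at most $d/L$. Hence the part of level at most $N$ has squared norm at most
$$\sum_{d\le N}q(d/L)^2\le qL^{-1/2}.$$
It contributes $O(qL^{-1/4})$. ∎

## 4. Continued fractions

For a word $\mathbf w=(b_1,\dots,b_n)$ of positive integers, let $K(\mathbf w)$ be its continuant, the denominator of $[0;b_1,\dots,b_n]$. It is invariant under reversal, and
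$$K(\mathbf w)K(\mathbf w')\le K(\mathbf{ww}')\le2K(\mathbf w)K(\mathbf w'),\qquad K(\mathbf w)\ge\max\Big(\prod b_j,\ \sum b_j,\ 2^{(n-1)/2}\Big).\tag{7}$$

Each rational in $(0,1)$ has a unique expansion of odd length, where the last letter may be $1$. The odd expansion of $\bar a/q$ is the reversal of that of $a/q$.

Fix a large $q$ and $3\le L\le q^{1/10}$. Put $Z=\sqrt q/L$. Let $W(x)$ be the longest initial segment of the expansion of $x$ whose continuant is at most $Z$. Let $\lambda$ be the law of $W(x)$ when $x$ is uniform in $[0,1]$.

For a reduced fraction $a/q'$ with $q/L\le q'\le q$, put $W^-=W(a/q')$ and $W^+=W(\bar a/q')$, the inverse being taken modulo $q'$. Since $2Z^2<q'$, (7) shows that the two segments do not overlap. Thus the odd expansion of $a/q'$ is
$$W^-\;W^0\;(\text{reversal of }W^+)$$
for some word $W^0$.

Let $\mathbb P$ be either of the following two measures:

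- the uniform measure on the fractions $a/q$ with $a$ in a coset of a subgroup of index $I$;
- the measure $\mathbb P_{\le q}$ conditioned on $q'\ge q/L$. The conditioning changes probabilities by $O(L^{-2})$.

Put $\varepsilon=IL^{-\kappa}\log\log q$, with $\kappa$ from Theorem 4 for $m=1$.

**Proposition 10.** For all sets of words $A,B$,
$$\mathbb P(W^-\in A,\ W^+\in B)=\lambda(A)\lambda(B)+O(\varepsilon).\tag{8}$$
Moreover, $K(W^0)\le L^4$ with probability $1-O(\varepsilon)$.

*Proof.* The numbers whose expansion begins with a given word of continuant at most $Z$ form an interval. Its endpoints have denominators at most $2Z<q'$. So $x\mapsto1_A(W(x))$ is a step function with $O(Z^2)=O(q'/L)$ jumps, none at a reduced fraction with denominator $q'$.

Sampling it at the points $a/q'$ gives a function on $\mathbb Z/q'$ with variation $O(q'/L)$ and mean $\lambda(A)+O(1/L)$. The same holds for $B$. Apply Theorem 4 twice, exchanging $a$ and $\bar a$ the second time. This gives
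$$\sum_{(a,q')=1}\chi(a)1_A(W^-)1_B(W^+)=\lambda(A)\lambda(B)\sum_{(a,q')=1}\chi(a)+O(q'L^{-\kappa}).$$
Now (8) follows from orthogonality of characters and $q'/\varphi(q')\ll\log\log q$.

If $K(W(x))=n$, the next convergent of $x$ has denominator greater than $Z$, so $nx$ is within $1/Z$ of an integer. Hence $\lambda\{K\le Z/L\}\le2/L$. By (8), both $K(W^\pm)$ exceed $Z/L$ with probability $1-O(\varepsilon)$. In that case (7) gives $K(W^0)\le qL^2/Z^2=L^4$. ∎

**Corollary 11 (removing the average).** Let $S$ be a real function on the rationals. Suppose there are real functions $S^\pm$ on words such that
$$|S-S^-(W^-)-S^+(W^+)|\le\Delta\quad\text{whenever }q/L\le q'\le q\text{ and }K(W^0)\le L^4.\tag{9}$$
Then, for all $x$,
$$\mathbb P_{\le q}(S\le x-2\Delta)-O(\sqrt\varepsilon)\le\mathbb P_q(S\le x)\le\mathbb P_{\le q}(S\le x+2\Delta)+O(\sqrt\varepsilon).$$
The same holds with $\mathbb P_q$ replaced by the uniform measure on a coset of index $I$.

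*Proof.* By Proposition 10, it suffices to show that the event $\{S^-+S^+\le x\}$ has the same probability under $\mathbb P$ and under $\lambda\otimes\lambda$, up to $O(\sqrt\varepsilon)$.

Partition $\mathbb R$ into $O(J)$ intervals, each of which is a single point or contains $S^-$ with $\lambda$-probability at most $1/J$. The event lies between the following two unions over the intervals $E$ of the partition:
$$\bigcup_E\{S^-\in E,\ s+S^+\le x\text{ for all }s\in E\},\qquad\bigcup_E\{S^-\in E,\ s+S^+\le x\text{ for some }s\in E\}.$$
By (8), each union has the same probability under the two measures, up to $O(J\varepsilon)$.

For each value of $S^+$, the two conditions differ for at most one interval $E$, and that interval is not a single point. So the unions differ in $\lambda\otimes\lambda$-measure by at most $1/J$. Take $J=\lceil\varepsilon^{-1/2}\rceil$. ∎

The standard expansion is obtained from the odd one by replacing a final pair $(b,1)$, if there is one, by $(b+1)$. When $K(W^0)\le L^4$, (7) gives $K(W^+)\ge\sqrt q/(4L^4)>1$. So this change takes place inside $W^+$, and we absorb it into $S^+$.

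From now on let $I\le(\log q)^{c_0}$, with $c_0=\kappa/10$.

*Proof of Theorem 1.* Take $L=(\log q)^B$, with the constant $B$ so large that $\varepsilon\le(\log q)^{-4}$. By (7), a word with continuant at most $L^4$ has total cost $O(\log L)$. Thus (9) holds for $S_c$ with $\Delta\ll\log\log q$. The first assertion follows from Corollary 11 and (K1).

For the second, (7) gives $S_c\ll\log q$ everywhere. Integrating the tail inequalities from Corollary 11 therefore yields
$$\big\|S_c-\mu_c\log q\big\|_{L^2(\mathbb P_q)}=\big\|S_c-\mu_c\log q\big\|_{L^2(\mathbb P_{\le q})}+O\big(\Delta+\varepsilon^{1/4}\log q\big).$$
Square this and use (K1). ∎

*Proof of Theorem 2.* Take $L=(\log q)^{1/5}$. Then $\varepsilon\to0$ and $L^4=o(\log q)$.

By the Barkan–Hickerson–Knuth formula [Hi],
$$12s(a,q)=\sum_j(-1)^{j+1}a_j+O(1),$$
and this also holds for the odd expansion. Reversing a word of odd length preserves the parity of each position. So by (7), both the Dedekind sum and $\sum_ja_j$ satisfy (9) with $\Delta\ll L^4$. Parts 1 and 2 follow from Corollary 11 and (K2), since the limit laws are continuous.

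If $K(W^0)\le L^4$ and $q$ is large, every letter of $W^0$ is less than $t\log q$. The event in part 3 then has the form $\{W^-\in A,\ W^+\in B\}$. By (8), its probability under our two measures differs by $o(1)$, and (K2) completes the proof. ∎

## 5. Modular symbols and additive twists

We prove Theorem 3. Constants may depend on $f$.

**Cutting the geodesic.** Let $\mathcal Y=\Gamma_0(m)\backslash SL_2(\mathbb R)$, with its invariant probability measure. Define
$$\psi(g)=\frac{(2\pi)^{k/2}}{\Gamma(k/2)}\,(g_{21}i+g_{22})^{-k}f(gi).$$
Since $f$ is cuspidal, $\psi$ and its derivatives along right translations are bounded on $\mathcal Y$. Put
$$\mathsf a(t)=\operatorname{diag}(e^{-t/2},e^{t/2}),\qquad I_T(g)=\int_0^T\psi(g\,\mathsf a(t))\,dt.$$
We have $u(x)\mathsf a(t)=\mathsf a(t)u(xe^t)$ and $v(y)\mathsf a(t)=\mathsf a(t)v(ye^{-t})$. Hence
$$|I_T(gu(x))-I_T(g)|\ll|x|e^T,\qquad|I_T(gv(y)\mathsf a(s))-I_T(g)|\ll|y|+|s|.\tag{10}$$

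Set $L=\exp((\log q)^{1/3})$ and $T=\log(q/L^2)$. Let $q/L\le q'\le q$. For a reduced fraction $a/q'$, let $d\in(0,q')$ be the inverse of $a$, and let $\gamma=\left(\begin{smallmatrix}a&b\\q'&d\end{smallmatrix}\right)\in SL_2(\mathbb Z)$. With $\omega=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$,
$$\gamma\,u(-d/q')\,\mathsf a(t)=u(a/q')\,\mathsf a(2\log q'-t)\,\omega,\qquad\psi(g\omega)=i^{-k}\psi(g).$$

Split $\mathcal L(a/q')=\int_{\mathbb R}\psi(u(a/q')\mathsf a(t))\,dt$ at $t=\log q'$, and apply these identities to the second part. The two tails in the cusps contribute $O(1)$. We obtain
$$\mathcal L(a/q')=U+i^kV+O(\log L),\qquad U=I_T(u(a/q')),\quad V=I_T(\gamma u(-d/q')).\tag{11}$$
The error is $o(\sqrt{\log q})$.

**Independence of the halves.** The coset $\Gamma_0(m)\gamma$ is determined by $(q':d)\in\mathbb P^1(\mathbb Z/m)$. Fix a set $\mathcal R$ of representatives for $\Gamma_0(m)\backslash SL_2(\mathbb Z)$. For $\rho\in\mathcal R$, let $p_\rho(q')$ be the $\mathbb P_{q'}$-probability that $\gamma\in\Gamma_0(m)\rho$.

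We claim that there is $\delta>0$ such that, for all $1$-Lipschitz functions $\theta_1,\theta_2$ bounded by $1$ on the range of $I_T$,
$$\mathbb E_{q'}\,\theta_1(U)\theta_2(V)=\int_0^1\theta_1(I_T(u(x)))\,dx\;\sum_{\rho\in\mathcal R}p_\rho(q')\int_0^1\theta_2(I_T(\rho u(-x)))\,dx+O(L^{-\delta}).\tag{12}$$

To see this, put $F(a)=\theta_1(I_T(u(a/q')))$. For $0\le d<q'$ put $G(d)=\theta_2(I_T(\rho_du(-d/q')))$. Here $\rho_d\in\mathcal R$ corresponds to $(q':d)$, and is the identity if $\gcd(q',d,m)>1$. The matrix $\rho_d$ depends only on $d$ modulo $m$.

By (10), Theorem 4 applies to $F$ and $G$, with a constant multiple of $L$ in place of $L$. It replaces $\theta_1(U)$ by $\langle F\rangle$, which equals the first integral in (12) up to $O(1/L)$.

It remains to average $G$ over the reduced residues. Fix a class $r$ modulo $m$. Let $h(x)$ be $\theta_2(I_T(\rho_ru(-x)))$ minus its mean on $[0,1]$. By (10), $h$ has variation $O(q'/L)$. So the sum of $h(d/q')$ over the $d\in[0,q')$ in any residue class is $O(q'/L)$. Möbius inversion gives
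$$\sum_{\substack{0\le d<q',\ (d,q')=1\\ d\equiv r\ (m)}}h(d/q')\ll\sum_{\substack{e\mid q'\\e\text{ squarefree}}}\min\Big(\frac{q'}L,\frac{q'}e\Big)\le q'L^{-1/4}\prod_{p\mid q'}(1+p^{-3/4}).$$
The product is $\exp(O((\log q)^{1/4}))=L^{o(1)}$. This proves (12).

**The starting cusp does not matter.** Fix $z\in\mathbb C$ and put
$$\Psi_T(g)=\exp\big(i\operatorname{Re}(zI_T(g))/\sqrt T\big),\qquad\phi_T(z)=\int_{\mathcal Y}\Psi_T.$$
We claim that, for each fixed $\rho\in SL_2(\mathbb Z)$ and either sign,
$$\int_0^1\Psi_T(\rho u(\pm x))\,dx=\phi_T(z)+o(1)\qquad(T\to\infty).\tag{13}$$

The argument is that of Eagleson [E]. By (10), $\Psi_T(\cdot\,\mathsf a(s))-\Psi_T\to0$ uniformly, for each fixed $s$. So every weak-$*$ limit point of $\Psi_T-\phi_T(z)$ is invariant under the geodesic flow and has mean zero. By ergodicity it vanishes. Hence the integral of $\Psi_T$ against any fixed absolutely continuous probability measure is $\phi_T(z)+o(1)$.

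Apply this to the law of $\rho u(\pm x)v(y)\mathsf a(s)$, with $(x,y,s)$ uniform in $[0,1]^3$. By (10), removing the factor $v(y)\mathsf a(s)$ changes $\Psi_T$ by $O(T^{-1/2})$. This proves (13).

**The limit law.** Since $\sum_\rho p_\rho(q')=1$, equations (11)–(13) give
$$\mathbb E_{q'}\exp\big(i\operatorname{Re}(z\mathcal L)/\sqrt T\big)=\phi_T(z)\,\phi_T(i^kz)+o(1),\tag{14}$$
uniformly for all integers $q'\in[q/L,q]$. The main term does not depend on $q'$.

Average (14) over the multiples $q'$ of $m$, with weights $\varphi(q')$. Denominators below $q/L$ carry a proportion $o(1)$ of the weight, and $T\sim\log q$. So (K3) gives
$$\phi_T(z)\phi_T(i^kz)\to e^{-C_f|z|^2/2}.$$
Now take $q'=q$ in (14). Lévy's continuity theorem gives the first assertion of Theorem 3.

**Moments.** Suppose $(q',m)=1$. By Möbius inversion, the reduced residues $d\in(0,q')$ are equidistributed modulo $m$, with error $O(2^{\omega(q')})$ in each class. So $p_\rho(q')=1/m+O(q^{-1/2})$ for the $m$ cosets $(1:j)$, and $p_\rho(q')=0$ for the others.

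We have $|U|,|V|\ll T$. Expand $|U+i^kV|^{2n}$ into monomials, rescale each by a power of $T$, and apply (12). This shows that $\mathbb E_{q'}|U+i^kV|^{2n}$ is the same, up to $O(T^{2n}L^{-\delta})=o(1)$, for all $q'\in[q/L,q]$ coprime to $m$.

By (K3) and (11), this quantity is $O((\log q)^n)$ for at least one such $q'$, and hence for all of them. Thus, if $(q,m)=1$, then $\mathbb E_q|\mathcal L|^{2n}\ll_n(\log q)^n$ for every $n$.

All powers of $|\mathcal L|/\sqrt{\log q}$ are therefore uniformly integrable, and convergence in law gives convergence of moments. Since $\mathbb E|X+iY|^{2n}=2^nn!$, Theorem 3 follows. ∎
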